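\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\ff}{\mathsf{f}}
\newcommand{\fg}{\mathsf{g}}
\newcommand{\jb}[1]{\langle #1\rangle}

\begin{document}

\title[Boltzmann's equation at and below the threshold]{Boltzmann's equation with nonnegative data at and below the Sobolev threshold $(d-1)/2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Boltzmann's equation with angular cut-off in $\R^d$, $d\ge2$, for kernels ranging from Maxwell molecules to hard spheres. The data are nonnegative and lie in a weighted space $L^2_vH^\alpha_x$. Local well-posedness is known for $\alpha>\frac{d-1}2$, and we prove it at the endpoint $\alpha=\frac{d-1}{2}$. We also prove existence, uniqueness, and stability in Lebesgue norms down to the scaling-critical exponent $\alpha=\frac{d-2}2$, locally for large data and globally for small data. (For hard spheres in the plane we need $\alpha>0$.) For positive $\alpha$ in $[\frac{d-2}2,\frac{d-1}2)$ we prove norm inflation forward in time, so the first result is sharp.
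\end{abstract}

\maketitle

\section{Introduction}

The density $f(t,x,v)\ge0$ of a dilute gas in $\R^d$ is governed by Boltzmann's equation
\begin{equation}\label{eq:B}
(\partial_t+v\cdot\nabla_x)f=Q^+(f,f)-Q^-(f,f),\qquad f(0)=f_0 .
\end{equation}
With $u=v_2-v$ and $P_\omega u=(\omega\cdot u)\omega$, the gain and loss terms are
\begin{gather*}
Q^+(f,g)(v)=\int_{\R^d}\int_{\Sp^{d-1}}\bb\Big(|u|,\omega\cdot\frac u{|u|}\Big)f(v+P_\omega u)\,g(v_2-P_\omega u)\,d\omega\,dv_2,\\
Q^-(f,g)=f\nu_g,\qquad \nu_g(v)=\int_{\R^d}\bar\bb(v-w)g(w)\,dw,\qquad \bar\bb=\int_{\Sp^{d-1}}\bb\,d\omega .
\end{gather*}
We assume that $0\le\bb\le C(1+|u|^A)$ for some $A\in[0,1]$. This covers cut-off Maxwell molecules ($A=0$) and hard spheres ($A=1$).

Global weak solutions exist for very general data \cite{DL}, but uniqueness results require more regularity or integrability. Chen, Denlinger and Pavlovi\'c \cite{CDP1} used the Wigner transform to prove local well-posedness in weighted spaces $L^2_vH^\alpha_x$ for $\alpha>\frac{d-1}2$. This is half a derivative above the scaling exponent
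\[
\alpha_c=\frac{d-2}2 .
\]
Below $\frac{d-1}2$ the solution map is not uniformly continuous. This was shown by X.~Chen and Holmer \cite{CH} for the constant kernel, by Chen, Shen and Zhang \cite{CSZ1} for soft potentials, and by Chen, Guo, Shen and Zhang \cite{CGSZ} for hard spheres in $d=3$. The forward-in-time mechanism in those papers is a rapid \emph{decrease} of the norm. They do not settle the endpoint. Nor do they say whether solutions with rougher nonnegative data exist, are unique, or keep their regularity.

Several results do involve the critical scale. For the constant kernel in the plane, \cite{CDP2} treats data that are small in $L^2$, and \cite{CDP3} develops a large-data $L^2$ theory with weak--strong uniqueness. For $d=3$ and Maxwell molecules or mildly soft potentials, \cite{CSZ2} proves global well-posedness for data that are small in $H^{1/2}_x$ and belong to $H^\alpha_x$ with $\alpha>1$. Small data in $L^d_{x,v}$-type spaces were studied in \cite{Ar,HJ}, and by He, Jiang, Kuo and Liang \cite{HJKL}, whose three-dimensional result includes hard spheres. Those spaces ask for more integrability in $v$, and for $d\ge3$ they do not contain $L^2_vH_x^{\alpha_c}$. Other recent low-regularity theories use $L^1$-based spaces with $d-1$ derivatives \cite{Ni}, or spaces of type $L^\infty_xL^1_v$ \cite{Qi}; see also \cite{HLPZ}.

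We answer the questions above for nonnegative data. Theorem \ref{thm:crit} lowers the regularity needed for existence and uniqueness in \cite{CDP1} from $\alpha>\frac{d-1}2$ to $\alpha\ge\alpha_c$, for large data and with weaker velocity weights. Theorem \ref{thm:end} shows that the Sobolev regularity itself is propagated, with continuous dependence, at $\alpha=\frac{d-1}2$. Theorem \ref{thm:infl} shows that this fails in between.

We dominate the solution by a solution of a gain-only problem. This idea goes back to Kaniel, Illner and Shinbrot \cite{KS,IS}, and it was used at critical regularity in \cite{CDP2,HJ,CSZ2}. Our estimate for the gain term comes from the right angle in the collision law, through the Loomis--Whitney inequality \cite{LW}. It loses no velocity moments, a feature shared by the Lebesgue estimates of \cite{HJKL}. We measure differences of solutions in a lower Lebesgue space, in the spirit of \cite{HJ}, and control fast particles there by the X-ray estimate of Drury and Christ. At the endpoint we keep the loss term on the left of the equation, where its sign removes a logarithmic divergence.

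\subsection*{Organization of the paper}
Section \ref{sec:main} states the results. Section \ref{sec:key} contains the bilinear estimates. The three theorems are proved in Sections \ref{sec:crit}, \ref{sec:end} and \ref{sec:infl}.

\section{Main Results}\label{sec:main}

\subsection{Notation and preliminaries}
Let $SF(t,x,v)=F(x-tv,v)$ be the free flow. For a function $f(t,x,v)$ and a time interval $I$, put
\[
f^\#(t,x,v)=f(t,x+tv,v),\qquad [f]_I(x,v)=\sup_{t\in I}|f^\#(t,x,v)| .
\]
A \emph{solution} is a function $f\ge0$ such that, for almost every $(x,v)$, both $Q^\pm(f,f)^\#$ are locally integrable in time and
\[
f^\#(t)=f_0+\int_0^t\big(Q^+(f,f)-Q^-(f,f)\big)^\#dt'\qquad\text{for all }t.
\]
Throughout the paper,
\[
\beta>\tfrac d2+1,\qquad\kappa\ge0,\qquad\tfrac1\sigma\in(0,2],\qquad \mu(v)=e^{\kappa\jb v^{1/\sigma}} .
\]
We write $X^\alpha=H^{\alpha,\beta,\sigma,\kappa}$ for the space with norm $\|\jb v^\beta\mu\jb{\nabla_x}^\alpha F\|_{L^2_{x,v}}$. Up to the Wigner transform and a rescaling of $\kappa$, these are the spaces of \cite{CDP1}.

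Let $Y_p$ be the space with norm $\|\jb v^\beta\mu F\|_{L^2_v(L^2_x\cap L^p_x)}$. Given $\alpha\ge\alpha_c$, we set $Y=Y_p$, where $p=d$ if $d\ge3$ or $\alpha=0$. If $d=2$ and $\alpha>0$, we fix any $p\in(2,3)$ with $1-\frac2p<\min(\alpha,\beta-2)$. By Sobolev embedding, $X^{\alpha_c}\subset Y_d$ and $X^\alpha\subset Y$.

We use two known estimates. The first is the kinetic Strichartz estimate \cite{CP,KT}. If $1\le a<\infty$, $0\le d\theta<\frac1a$ and $\frac1a+\theta\le1$, then
\begin{equation}\label{eq:Str}
\|SF\|_{L^q_tL^r_xL^m_v}\lesssim\|F\|_{L^a_{x,v}},\qquad \tfrac1q=d\theta,\quad\tfrac1r=\tfrac1a-\theta,\quad\tfrac1m=\tfrac1a+\theta .
\end{equation}
It has a variant for $p\ge2$. If $0\le d\theta<\frac1p$, then
\begin{equation}\label{eq:Str2}
\|SF\|_{L^q_tL^r_xL^m_v}\lesssim\|F\|_{L^2_vL^p_x},\qquad \tfrac1q=d\theta,\quad\tfrac1r=\tfrac1p-\theta,\quad\tfrac1m=\tfrac12+\theta .
\end{equation}
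To see this, let $z(v)=\|F(\cdot,v)\|_{L^p}$, apply \eqref{eq:Str} with $a=p$ to $Fz^{2/p-1}$, and use H\"older's inequality in $v$.

The second is the $L^{(d+1)/2}\to L^{d+1}$ bound for the X-ray transform \cite{Dr,Ch}, in dual form. If $\Psi(x,\theta)\ge0$ is constant along each line $x+\R\theta$, then
\begin{equation}\label{eq:DC}
\Big\|\int_{\Sp^{d-1}}\Psi\,d\theta\Big\|_{L_x^{\frac{d+1}{d-1}}}\lesssim\Big(\int_{\Sp^{d-1}}\int_{\theta^\perp}\Psi^{\frac{d+1}d}\,dx\,d\theta\Big)^{\frac d{d+1}} .
\end{equation}

\subsection{Warm-up: Three free streams}
The two incoming velocities of a collision form a right angle at each outgoing velocity. The next lemma shows why traces on two-dimensional planes, and hence $\frac{d-2}2$ derivatives, should control the gain term.

\begin{lemma}\label{lem:LW}
Let $v^*-v_1$ and $v^*-v_2$ be nonzero and orthogonal, and let $\Pi$ be their span. For $F,G,\phi\ge0$ on $\R^d$,
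\[
\iint F(x-tv_1)G(x-tv_2)\phi(x-tv^*)\,dx\,dt\le\frac{\|F\|_{L^2}\|\phi\|_{L^2}\sup_y\|G\|_{L^2(y+\Pi)}}{|v^*-v_1|^{1/2}|v^*-v_2|^{1/2}} .
\]
\end{lemma}

\begin{proof}
Let $l_i=|v^*-v_i|$ and replace $x$ by $x+tv^*$. On each translate of $\Pi$, in suitable orthonormal coordinates, the integral is
\[
\iiint F(x_1+l_1t,x_2)\,G(x_1,x_2+l_2t)\,\phi(x_1,x_2)\,dt\,dx_1dx_2 .
\]
Apply Cauchy--Schwarz in $t$, then in $(x_1,x_2)$, and finally in $\Pi^\perp$.
\end{proof}

\subsection{The main result down to the critical exponent}

\begin{theorem}\label{thm:crit}
Let $\alpha\ge\frac{d-2}2$. If $d=2$ and $A=1$, assume also that $\alpha>0$. There is $\eta>0$ with the following property. Suppose that $0\le f_0\le F_0$ with $F_0\in X^\alpha$, and that one of these conditions holds:
\begin{itemize}
\item[(L)] $A<1$ or $\kappa>0$;
\item[(G)] $\|F_0\|_{X^{\alpha_c}}<\eta$.
\end{itemize}
Then the following statements hold on an interval $\mathcal I$, which is $[0,T]$ for some $T>0$ in case \textup{(L)}, and $[0,\infty)$ in case \textup{(G)}.
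\begin{enumerate}
\item There is a solution $f\in C(\mathcal I;Y)$ of \eqref{eq:B} with $[f]_{\mathcal I}\le M$, for some $M$ with $\|M\|_{X^\alpha}\le2\|F_0\|_{X^\alpha}$.
\item It is the only solution with $[f]_I\in Y$ for all compact $I\subset\mathcal I$.
\item If $f_0=F_0$ and $0\le f_{0,j}\to f_0$ in $X^\alpha$, then for large $j$ the solutions $f_j$ exist on $\mathcal I$, and $[f_j-f]_I\to0$ in $Y$ for all compact $I\subset\mathcal I$.
\item In case \textup{(G)}, $f^\#(t)$ converges in $Y$ as $t\to\infty$.
\end{enumerate}
In case \textup{(L)}, $T$ is uniform for $F_0$ in bounded subsets of $H^{\alpha_1,\beta_1,\sigma,\kappa}$ whenever $\alpha_1>\alpha$ and $\beta_1>\beta$.
\end{theorem}

\begin{remark}
In \cite{CDP1} one needs $\beta>d$. For $A\ge\frac12$ one also needs an exponential weight with $\frac1\sigma>2A-1$ that weakens in time. Theorem \ref{thm:crit} loses no weight. Polynomial weights suffice, except for large data when $A=1$, where any stretched exponential will do. If $d=2$, $\alpha=0$ and $A<1$, then $Y=X^0$, and the theorem gives well-posedness in the critical space itself.
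\end{remark}

\subsection{The main result at the endpoint}

\begin{theorem}\label{thm:end}
Let $\alpha=\frac{d-1}2$, $\frac1\sigma>2A-1$ and $\kappa,\lambda>0$. If $A<\frac12$, we also allow $\lambda=0$ and $\kappa\ge0$. For every $R>0$ there is $T>0$ such that each $f_0\ge0$ with $\|f_0\|_{X^\alpha}\le R$ has a solution on $[0,T]$ with
\[
\sup_{0\le t\le T}\|f(t)\|_{H^{\alpha,\beta,\sigma,\kappa-\lambda t}}\le C\|f_0\|_{X^\alpha}.
\]
The map $f_0\mapsto e^{-\lambda t\jb v^{1/\sigma}}f$ is continuous from this set of data into $C([0,T];X^\alpha)$. The solution is unique in the sense of Theorem \ref{thm:crit}, applied with any $\beta_0\in(\frac d2+1,\beta)$ in place of $\beta$.
\end{theorem}

\subsection{Interpretation of the threshold}
Theorem \ref{thm:crit} places a majorant of the solution in $X^\alpha$, rather than the solution itself. The next result shows that this is unavoidable.

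\begin{theorem}\label{thm:infl}
Let $\frac{d-2}2\le\alpha<\frac{d-1}2$ and $\alpha>0$. Suppose that $\bb$ does not vanish almost everywhere. For all $t_0,\varepsilon>0$ there is $0\le f_0\in C_c^\infty$ with $\|f_0\|_{X^\alpha}\le\varepsilon$ whose global solution satisfies
\[
\|f(t_0)\|_{L^2(|v|\le1;\,H^\alpha_x)}\ge\varepsilon^{-1}.
\]
\end{theorem}

Thus, for nonnegative data, $\frac{d-1}2$ is the exact threshold for propagation of regularity, and it is attained. It is not a threshold for existence or uniqueness. Nonnegativity is essential to our proofs, and we claim nothing about signed data or the Boltzmann hierarchy. As in \cite{CDP1}, uniqueness is conditional on an auxiliary norm.

\section{The key proposition}\label{sec:key}

For $T\in(0,\infty]$, a bounded interval $I$ and $M\ge0$, define
\begin{align*}
\cB_T(F,G)&=\int_\R e^{1-|t|/T}\,Q^+(SF,SG)^\#\,dt,\\
\cT_{M,I}H&=\int_I\big(Q^+(SM,SH)+Q^+(SH,SM)+Q^-(SM,SH)\big)^\#\,dt .
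\end{align*}
If $\alpha>0$, set $A_\star=1$ and $a=\frac{d+1}d$. If $\alpha=0$ (so that $d=2$ and $A<1$), fix $A_\star\in(A,1)$ and define $a\in(\frac75,\frac32)$ by
\[
\tfrac1a=\tfrac23A_\star+\tfrac57(1-A_\star).
\]
Let $a'$ be the conjugate exponent. Our assumptions on $\beta$ and $p$ allow us to fix $k$ with
\begin{equation}\label{eq:k}
1<k\le\tfrac{2\beta}{a'},\qquad \beta>k+1+d\big(\tfrac12-\tfrac1p\big).
\end{equation}
Let $E$ be the space with norm $\|\jb v^k\mu H\|_{L^a_{x,v}}$.

\begin{proposition}\label{prop:key}
For $\alpha_1\ge0$, with constants independent of $T$ and $I$,
\begin{align}
\|\cB_T(F,G)\|_{X^0}&\lesssim\min\big(\|F\|_{X^0}\|G\|_{X^{\alpha_c}},\ \|F\|_{X^{\alpha_c}}\|G\|_{X^0}\big),\label{eq:K1}\\
\|\cB_T(F,G)\|_{X^{\alpha_1}}&\lesssim\|F\|_{X^{\alpha_1}}\|G\|_{X^{\alpha_c}}+\|F\|_{X^{\alpha_c}}\|G\|_{X^{\alpha_1}},\label{eq:K2}\\
\|\cT_{M,I}H\|_E&\lesssim\big(\|M\|_{Y_d}+|I|^{1-d/p}\|M\|_Y\big)\|H\|_E,\label{eq:K3}\\
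\|\mu\,\cT_{M,I}H\|_{L^1_{x,v}}&\lesssim|I|\,\|M\|_{X^0}\|H\|_{X^0}.\label{eq:K4}
\end{align}
\end{proposition}

\subsection*{Collision geometry}
Let $u=v_2-v_1$ and $v^*=v_1+P_\omega u$. Up to the sign of the angular argument of $\bb$, which is irrelevant here,
\[
\int Q^+(f,g)\phi\,dv=\iiint\bb\,f(v_1)g(v_2)\phi(v^*)\,d\omega\,dv_1dv_2 .
\]
Write $\omega=\cos\vartheta\,\frac u{|u|}+\sin\vartheta\,n$, where $n\perp u$ is a unit vector. Put
\[
c=|\cos\vartheta|,\qquad s=\sin\vartheta,\qquad d\Sigma=dn\,dv_1dv_2,
\]
so that $d\omega=s^{d-2}d\vartheta\,dn$. The vectors $v^*-v_1$ and $v^*-v_2$ are orthogonal, have lengths $c|u|$ and $s|u|$, and span $\Pi=\operatorname{span}(u,n)$. By rotation invariance, for fixed $\vartheta$,
\begin{equation}\label{eq:marg}
\begin{aligned}
\int\psi(v_1,v^*)\,d\Sigma&=Cc^{-d}\iint\psi(v_1,v^*)\,dv_1dv^*,\\
\int\psi(v_2,v^*)\,d\Sigma&=Cs^{-d}\iint\psi(v_2,v^*)\,dv_2dv^*.
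\end{aligned}
\end{equation}
The use of such identities angle by angle is familiar from \cite{ACG}.

Conservation of energy and $\frac1\sigma\le2$ give $\mu(v^*)\le\mu(v_1)\mu(v_2)$. Together with $\bb\lesssim\jb{v_1}\jb{v_2}$, Cauchy--Schwarz in $x$, and $\beta>\frac d2+1$, this proves \eqref{eq:K4}.

For the other estimates we absorb $\mu$ into the functions. This replaces $\bb$ by the \emph{effective kernel} $\bb\,\mu(v^*)/(\mu(v_1)\mu(v_2))$ in the gain term, and by $\bb/\mu(v_2)$ in the loss term. Both are at most a constant times
\[
\bb_\star=(1+|u|)^{A_\star}(cs)^{-\delta},\qquad\delta=\tfrac1{4d}.
\]
We prove \eqref{eq:K1}--\eqref{eq:K3} with $\mu=1$ for every nonnegative kernel $\le\bb_\star$ that depends only on $(v_1,v_2,\omega)$. The extra angular singularity will be used in Lemma \ref{lem:short}.

\begin{lemma}\label{lem:vel}
Let $\beta_1>\frac d2$ and $0\le\gamma<\frac d2$. Uniformly in $\vartheta$,
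\[
\int(1+|u|^{-\gamma})\frac{\jb{v^*}^{\beta_1}}{\jb{v_1}^{\beta_1}\jb{v_2}^{\beta_1}}\,\Gamma\,\phi(v^*)\,d\Sigma\lesssim\|\Gamma\|_{L^2(d\Sigma)}\|\phi\|_{L^2}.
\]
\end{lemma}

\begin{proof}
We have $\jb{v^*}\le2\jb{v_1}+c\jb{v_2}$ and $\jb{v^*}\le2\jb{v_2}+s\jb{v_1}$. Since $\max(c,s)\ge2^{-1/2}$, it follows that $\jb{v^*}\lesssim s\jb{v_1}+c\jb{v_2}$. So the quotient of weights is $\lesssim c^{\beta_1}\jb{v_1}^{-\beta_1}+s^{\beta_1}\jb{v_2}^{-\beta_1}$.

Apply Cauchy--Schwarz. By \eqref{eq:marg} and $|u|\ge|v^*-v_1|$, the first of these two terms leads to
\[
c^{2\beta_1-d}\iint(1+|v^*-v_1|^{-\gamma})^2\jb{v_1}^{-2\beta_1}\phi(v^*)^2\,dv_1dv^*\lesssim\|\phi\|_{L^2}^2 .
\]
The second is symmetric.
\end{proof}

\begin{lemma}\label{lem:trace}
Uniformly in $u\ne0$,
\[
\int\sup_y\|G\|^2_{L^2(y+\operatorname{span}(u,n))}\,dn\lesssim\|G\|^2_{H^{\alpha_c}(\R^d)} .
\]
\end{lemma}

\begin{proof}
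This is trivial for $d=2$, so let $d\ge3$. By Fourier inversion in $\Pi^\perp$, the supremum is $\lesssim\int_{\Pi^\perp}|\widehat{|G|^2}|$. Integrating in $n$ gives a constant times
\[
\int_{u^\perp}\frac{|\widehat{|G|^2}(\xi)|}{|\xi|}\,d\xi\lesssim\int_\R\iint_{u^\perp\times u^\perp}\frac{|\hat G(l,\xi)|\,|\hat G(l,\xi')|}{|\xi-\xi'|}\,d\xi\,d\xi'\,dl ,
\]
where $l$ is the frequency in the direction of $u$. We have
\[
\int_{\R^{d-1}}|\xi-\xi'|^{-1}\big(|\xi|/|\xi'|\big)^{d-3/2}d\xi'=C|\xi|^{d-2}.
\]
Schur's test therefore bounds the expression above by $C\iint|\xi|^{d-2}|\hat G|^2d\xi\,dl$.
\end{proof}

\subsection*{Gain Term}
Pair $\cB_T(F,G)$ with $\jb v^\beta\phi$, where $\phi\in L^2_{x,v}$. For fixed velocities, Lemma \ref{lem:LW} bounds the integral in $(t,x)$. Since $|v^*-v_1|\,|v^*-v_2|=cs|u|^2$, the pairing is at most a constant times
\[
\int_0^\pi\frac{d\vartheta}{(cs)^{\frac12+\delta}}\int(1+|u|^{-1})\frac{\jb{v^*}^\beta}{\jb{v_1}^\beta\jb{v_2}^\beta}\,\Gamma\,\|\phi(\cdot,v^*)\|_{L^2}\,d\Sigma,
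\]
where
\[
\Gamma=\jb{v_1}^\beta\|F(\cdot,v_1)\|_{L^2}\,\jb{v_2}^\beta\sup_y\|G(\cdot,v_2)\|_{L^2(y+\Pi)}.
\]
The factor $|u|^{-1}$ from Lemma \ref{lem:LW} has cancelled the growth of the kernel. By Lemma \ref{lem:trace}, $\|\Gamma\|_{L^2(d\Sigma)}\lesssim\|F\|_{X^0}\|G\|_{X^{\alpha_c}}$. Lemma \ref{lem:vel} now gives the first bound in \eqref{eq:K1} when $d\ge3$. When $d=2$, it handles the region $|u|\ge1$.

If $d=2$ and $|u|\le1$, the quotient of weights is bounded. Write $fg\phi=(fg)^{1/2}(f\phi)^{1/2}(g\phi)^{1/2}$ and use \eqref{eq:marg} to get
\[
\int f(v_1)g(v_2)\phi(v^*)\,d\Sigma\lesssim(cs)^{-2/3}\|f\|_{L^{3/2}}\|g\|_{L^{3/2}}\|\phi\|_{L^{3/2}} .
\]
Since $\frac23+\delta<1$, we conclude by H\"older's inequality and the $L^3_{t,x}L^{3/2}_v$ estimate in \eqref{eq:Str}, which is the case $a=2$, $\theta=\frac16$. Exchanging $F$ and $G$ gives the second bound in \eqref{eq:K1}.

To prove \eqref{eq:K2}, let $F^\natural$ be the function whose Fourier transform in $x$ is $|\hat F|$. For $T<\infty$ the function $e^{-|t|/T}$ has a positive Fourier transform. Hence $\widehat{\cB_T(F,G)}$ is an integral of $\hat F\hat G$ against a nonnegative kernel, and
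\[
\jb\xi^{\alpha_1}\big|\widehat{\cB_T(F,G)}\big|\lesssim\big(\cB_T(\jb{\nabla}^{\alpha_1}F^\natural,G^\natural)+\cB_T(F^\natural,\jb{\nabla}^{\alpha_1}G^\natural)\big)^{\wedge}.
\]
Now apply \eqref{eq:K1}. The case $T=\infty$ follows by passing to the limit.

\subsection*{Loss Term and slow particles}
We turn to \eqref{eq:K3}. We may assume $H\ge0$. Let $h=\jb v^kH$, and let $\phi\ge0$ with $\|\phi\|_{L^{a'}}=1$. Call $w$ the velocity of $M$ and $v$ the velocity of $H$, and put $u=v-w$. By duality, each of the three terms of $\cT_{M,I}$ leads to an integral
\[
\int\bb_\star\frac{\jb{v^*}^k}{\jb v^k}\,SM(w)\,Sh(v)\,S\phi(v^*)\,d\omega\,dv\,dw\,dx\,dt .
\]
Here $v^*=w+P_\omega u$ or $v^*=v-P_\omega u$ for the gain terms, and $v^*=w$ for the loss term. Let $\rho=|v^*-w|/|u|$, which equals $c$, $s$ or $0$ respectively. Then $\jb{v^*}\le2\jb w+\rho\jb v$. Treating $|u|\le1$ and $|u|\ge1$ separately, we find
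\begin{equation}\label{eq:split}
(1+|u|)^{A_\star}\frac{\jb{v^*}^k}{\jb v^k}\lesssim\jb w^{k+1}\jb v^{1-k}+\rho^k|u|^{A_\star}.
\end{equation}

Consider the first term on the right. For functions of velocity alone,
\begin{equation}\label{eq:young}
\iiint(cs)^{-\delta}M(w)h(v)\phi(v^*)\,d\omega\,dv\,dw\lesssim\|M\|_{L^a}\|h\|_{L^1}\|\phi\|_{L^{a'}} .
\end{equation}
For the loss term this is H\"older's inequality. For the gain terms, fix $v$ and $\vartheta$ and apply H\"older's inequality and \eqref{eq:marg}. This costs at most $(cs)^{-d/a'}$, and $\delta+\frac d{a'}<1$ because $a'\ge d+1$. So the first term of \eqref{eq:split} contributes at most
\begin{equation}\label{eq:slow}
C\int_I\Big\|\,\|\jb v^{1-k}Sh\|_{L^1_v}\,\|\jb w^{k+1}SM\|_{L^a_w}\Big\|_{L^a_x}dt .
\end{equation}

Apply \eqref{eq:Str} to $h$ with $\theta_1=\frac1{a'}-\epsilon$. Apply \eqref{eq:Str2} to $\jb w^\beta M$ with $\theta_2=\frac1p-\theta_1$. If $\alpha>0$, we take $\epsilon>0$ small. Both choices are then admissible, since $\frac{d-1}p<\frac d{d+1}$. If $\alpha=0$, we take $\epsilon=0$, and both choices are admissible because $\frac43<a<\frac32$. The resulting exponents satisfy
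\[
\tfrac1{q_1}+\tfrac1{q_2}=\tfrac dp\le1,\qquad\tfrac1{r_1}+\tfrac1{r_2}=\tfrac1a,\qquad\tfrac1{m_1}=1-\epsilon,\qquad\tfrac1{m_2}=\tfrac1a-\big(\tfrac12-\tfrac1p-\epsilon\big)\le\tfrac1a.
\]
By \eqref{eq:k}, the spare weights $\jb v^{1-k}$ and $\jb w^{k+1-\beta}$ convert $L^{m_1}$ and $L^{m_2}$ into $L^1$ and $L^a$. Hence \eqref{eq:slow} is $\lesssim|I|^{1-d/p}\|M\|_Y\|h\|_{L^a}$.

\subsection*{Fast particles}
The second term of \eqref{eq:split} occurs only in the gain terms. For $B\in[0,1]$ put
\[
J_B(h,\phi)=\int(cs)^{-\delta}\rho^k|u|^B\,SM(w)\,Sh(v)\,S\phi(v^*)\,d\omega\,dv\,dw\,dx\,dt .
\]
We claim that
\begin{equation}\label{eq:fast}
J_1(h,\phi)\lesssim\|M\|_{L^1_wL^d_x}\|h\|_{L^{(d+1)/d}}\|\phi\|_{L^{d+1}} .
\end{equation}

Fix $w$. By a Galilean transformation we may take $w=0$. Write $v=r\theta$ and $v^*=\rho r\theta^*$ with unit vectors $\theta,\theta^*$, so that $\rho=\theta\cdot\theta^*$. The image of $d\omega$ under $\omega\mapsto\theta^*$ lies on the hemisphere $\rho>0$. Its density is $2$ when $\rho=c$, and $2(s/c)^{d-2}$ when $\rho=s$. In both cases it is at most $2(1-\rho^2)^{-(d-2)/2}$. Define
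\begin{align*}
\Psi_1(x,\theta)&=\Big(\iint h(x-\tau\theta,r\theta)^{\frac{d+1}d}r^{d-1}d\tau\,dr\Big)^{\frac d{d+1}},\\
\Psi_2(x,\theta)&=\Big(\iint\phi(x-\tau\theta,r\theta)^{d+1}r^{d-1}d\tau\,dr\Big)^{\frac1{d+1}}.
\end{align*}
The substitution $\tau=tr$ absorbs the factor $|u|=r$. H\"older's inequality in $(\tau,r)$ then gives
\[
\iint h(x-tr\theta,r\theta)\,\phi(x-t\rho r\theta^*,\rho r\theta^*)\,r^d\,dt\,dr\le\rho^{-1}\Psi_1(x,\theta)\Psi_2(x,\theta^*).
\]
The remaining angular kernel is $\lesssim\rho^{k-1-\delta}(1-\rho^2)^{-(d-2+\delta)/2}$. Since $k>1$ and $\delta=\frac1{4d}$, it lies in $L^{d/(d-1)}(d\theta^*)$ uniformly in $\theta$. So this value of $w$ contributes at most
\[
C\int M(x,w)\,\|\Psi_1(x,\cdot)\|_{L^1_\theta}\,\|\Psi_2(x,\cdot)\|_{L^d_\theta}\,dx .
\]
Apply \eqref{eq:DC} to $\Psi_1$ and to $\Psi_2^d$. It bounds the last two factors in $L_x^{\frac{d+1}{d-1}}$ and $L_x^{\frac{d(d+1)}{d-1}}$, by $\|h\|_{L^{(d+1)/d}}$ and $\|\phi\|_{L^{d+1}}$ respectively. Since
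\[
\tfrac1d+\tfrac{d-1}{d+1}+\tfrac{d-1}{d(d+1)}=1,
\]
H\"older's inequality and integration in $w$ give \eqref{eq:fast}. As $\|M\|_{L^1_wL^d_x}\lesssim\|M\|_{Y_d}$, this proves \eqref{eq:K3} for $\alpha>0$.

If $\alpha=0$, the argument for slow particles, run with exponent $\frac75$ and no weights, gives $J_0(h,\phi)\lesssim\|M\|_{L^2}\|h\|_{L^{7/5}}\|\phi\|_{L^{7/2}}$. By H\"older's inequality and the definition of $a$,
\[
J_{A_\star}(h,\phi)\le J_1\big(h^{2a/3},\phi^{a'/3}\big)^{A_\star}J_0\big(h^{5a/7},\phi^{2a'/7}\big)^{1-A_\star}\lesssim\|M\|_{Y_2}\|h\|_{L^a}.
\]
This completes the proof of Proposition \ref{prop:key}.\qed

\subsection*{Short times}

\begin{lemma}\label{lem:short}
Assume \textup{(L)}.
\begin{enumerate}
\item For $F\in X^\alpha$, the norms of $\cB_T(F,\cdot)$ and $\cB_T(\cdot,F)$ on $X^\alpha$ tend to $0$ as $T\to0$. The convergence is uniform on bounded subsets of $H^{\alpha_1,\beta_1,\sigma,\kappa}$ if $\alpha_1>\alpha$ and $\beta_1>\beta$.
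\item For $0\le M\in Y$, the norm of $\cT_{M,I}$ on $E$ tends to $0$ as $|I|\to0$, uniformly in the position of $I$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:K2} and \eqref{eq:K3}, we may replace $F$ and $M$ by their truncations to velocities $|w|\le R_0$ and spatial frequencies $\lesssim R_0$. (For $M$ we then take the absolute value.) The error is small for large $R_0$, uniformly on the sets named in (1).

Fix $\epsilon>0$. If $R$ is large enough, the effective kernels are at most $\epsilon\bb_\star$ on $\{|w|\le R_0,\ |u|\ge R\}$. This is clear if $A<1$, because then $A<A_\star$. It is also clear where $cs$ is small. Suppose that $\kappa>0$ and that $cs$ is bounded below. Then $\rho$ stays away from $1$, while $|v^*|\le R_0+\rho|u|$ and $|v|\ge|u|-R_0$. Hence $\mu(v^*)/\mu(v)\to0$ uniformly as $|u|\to\infty$. So the region $|u|\ge R$ contributes $O(\epsilon)$ to the operator norms.

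On $|u|\le R$ all velocities are bounded, and it suffices to estimate at each fixed time. For (1), the truncated $F$ is a multiplier of $H^\alpha_x$, and we use Lemma \ref{lem:vel}. For (2), the truncated $M$ lies in $L^2_vL^\infty_x$, and we use \eqref{eq:young}. Integration in time gives contributions $O(T)$ and $O(|I|)$.
\end{proof}

\section{Proof of Theorem \ref{thm:crit}}\label{sec:crit}

\subsection*{The majorant}
We first find $M\ge0$ with
\begin{equation}\label{eq:M}
M=F_0+\cB_T(M,M).
\end{equation}
In case (L), use Lemma \ref{lem:short} to choose $T$ so that $\cB_T(F_0,\cdot)$ and $\cB_T(\cdot,F_0)$ have norm less than $\epsilon$ on $X^\alpha$. If $\epsilon$ is small in terms of $\|F_0\|_{X^\alpha}$, then by \eqref{eq:K2} the map $Z\mapsto\cB_T(F_0+Z,F_0+Z)$ is a contraction on
\[
\{Z\ge0:\ \|Z\|_{X^\alpha}\le2\epsilon\|F_0\|_{X^\alpha}\}.
\]
The same $T$ works in a neighborhood of $F_0$, and $T$ has the asserted uniformity.

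In case (G), take $T=\infty$ and contract in $X^{\alpha_c}$. If $\eta$ is small, \eqref{eq:K2} applied to the iterates also gives
\begin{equation}\label{eq:Mb}
\|M\|_{X^{\alpha_1}}\le2\|F_0\|_{X^{\alpha_1}}\qquad\text{for }\alpha_1\in\{0,\alpha_c,\alpha\}.
\end{equation}

In both cases there is $\tau>0$ such that
\begin{equation}\label{eq:small}
\|\cT_{M,I}\|_{E\to E}\le\tfrac18\qquad\text{whenever }|I|\le\tau .
\end{equation}
This follows from Lemma \ref{lem:short} in case (L), and from \eqref{eq:K3} in case (G). Also, $E$ interpolates between the norms $\|\mu\,\cdot\|_{L^1}$ and $\|\cdot\|_{X^0}$, because $k\le2\beta/a'$. So \eqref{eq:K4} gives, for $H\ge0$,
\begin{equation}\label{eq:int}
\|\min(M,\cT_{M,I}H)\|_E\le C(|I|,\|M\|_{X^0})\,\|H\|_{X^0}^{1-2/a'} .
\end{equation}

\subsection*{Existence}
Given $f$ with $0\le f^\#\le M$, let $g$ solve the linear problem
\begin{equation}\label{eq:lin}
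(\partial_t+v\cdot\nabla_x+\nu_f)g=Q^+(f,f),\qquad g(0)=f_0 .
\end{equation}
The coefficients are locally integrable along almost every characteristic, by \eqref{eq:M} and the bound $\|\nu_{SM}(t,\cdot,v)\|_{L^2_x}\lesssim\jb v$. Since $\nu_f\ge0$, \eqref{eq:M} gives $0\le g^\#\le M$.

If $(\tilde f,\tilde g)$ is a second such pair, then
\[
(\partial_t+v\cdot\nabla_x+\nu_f)(g-\tilde g)=Q^+(f-\tilde f,f)+Q^+(\tilde f,f-\tilde f)-Q^-(\tilde g,f-\tilde f).
\]
Using $\nu_f\ge0$ again, on $I=[t_0,t_1]$ we obtain
\begin{equation}\label{eq:diff}
[g-\tilde g]_I\le|(g-\tilde g)^\#(t_0)|+\cT_{M,I}[f-\tilde f]_I .
\end{equation}

Iterate \eqref{eq:lin}, starting from $f^{(1)}=Sf_0$. Divide a compact interval $[0,T']\subset\mathcal I$ into consecutive intervals $I_1,I_2,\dots$ of length at most $\tau$, and put
\[
D_{j,i}=\|[f^{(j+1)}-f^{(j)}]_{I_i}\|_E,\qquad D_{j,0}=0.
\]
Since $[f^{(2)}-f^{(1)}]_{[0,T']}\le\min(M,\cT_{M,[0,T']}M)$, \eqref{eq:int} shows that $D_{1,i}<\infty$. For $j\ge2$, \eqref{eq:small} and \eqref{eq:diff} give $D_{j,i}\le D_{j,i-1}+\frac18D_{j-1,i}$. By induction on $i$, $\sum_jD_{j,i}<\infty$.

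Thus $f^{(j)\#}$ converges, locally uniformly in $t$, for almost every $(x,v)$. By dominated convergence, the limit $f$ is a solution and belongs to $C(\mathcal I;Y)$. This proves (1).

We also have $\int_0^tQ^-(f,f)^\#\le f_0+\int_0^tQ^+(f,f)^\#\le M$. In case (G) both integrals therefore converge pointwise as $t\to\infty$. Statement (4) follows by dominated convergence.

\subsection*{Stability and uniqueness}
Let $f,\tilde f$ be solutions on $I=[t_0,t_1]$ with a common majorant $M\in Y$ such that $\|\cT_{M,I}\|\le\frac12$. Put
\[
h_0=|(f-\tilde f)^\#(t_0)|,\qquad K=[f-\tilde f]_I-h_0\ge0.
\]
Then $K\le M$, and \eqref{eq:diff} gives $K\le\cT_{M,I}M$. So $K\in E$ by \eqref{eq:int}. The same inequality \eqref{eq:diff} gives $K\le\min(M,\cT_{M,I}h_0)+\cT_{M,I}K$. Hence
\begin{equation}\label{eq:stab}
\|K\|_E\lesssim\|h_0\|_{X^0}^{1-2/a'},\qquad \|[f-\tilde f]_I\|_E\le2\|h_0\|_E .
\end{equation}

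For (2), let $\tilde f$ be another solution in the stated class, and suppose it agrees with $f$ up to time $t_0$. As $I=[t_0,t_1]$ shrinks to $t_0$, the common majorant $[f]_I+[\tilde f]_I$ decreases to $2f^\#(t_0)\le2M$. The convergence holds pointwise, hence in $Y$. By \eqref{eq:K3} and \eqref{eq:small}, the operator associated with this majorant has norm at most $\frac12$ when $I$ is short. Then \eqref{eq:stab} gives $f=\tilde f$ on $I$, and (2) follows.

For (3), it suffices to treat subsequences along which $\sum_j\|f_{0,j}-f_0\|_{X^\alpha}$ is small. The Bessel kernel is positive, so
\[
f_0+\sum_j\jb{\nabla_x}^{-\alpha}\big|\jb{\nabla_x}^\alpha(f_{0,j}-f_0)\big|
\]
dominates all the data and is close to $f_0$ in $X^\alpha$. All the solutions therefore have a common majorant $M\in Y$ on $\mathcal I$. By \eqref{eq:stab}, $[f_j-f]_{I_1}\to0$ in measure, and hence in $Y$ by dominated convergence. Repeating this on $I_2,I_3,\dots$ proves (3).\qed

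\section{Proof of Theorem \ref{thm:end}}\label{sec:end}

Now $\alpha=\frac{d-1}2$. Apply Theorem \ref{thm:crit} with exponents $\alpha-\frac14$ and $\beta_0$. It gives the solution, as the limit of the iteration \eqref{eq:lin}, on an interval $[0,T]$ that depends only on $R$. We shrink $T$ so that $T\le1$ and $\lambda T\le\kappa$. It remains to bound the iterates in $X^\alpha$.

\subsection*{Norms}
Let $P_N$, $N=1,2,4,\dots$, be Littlewood--Paley projections in $x$, with $P_N$ supported in $\frac N2\le|\xi|\le2N$ for $N\ge2$. To prove continuity later, we include two auxiliary weights, in the manner of frequency envelopes \cite{Tao}. The first is a concave nondecreasing function $\psi\ge1$ on $[0,\infty)$. The second is a sequence with $\zeta_1=1$ and $\zeta_N\le\zeta_{2N}\le2^{1/16}\zeta_N$. No constant below depends on $\psi$ or $\zeta$. Put
\[
\mu_t(v)=\psi(\jb v^2)\,e^{(\kappa-\lambda t)\jb v^{1/\sigma}}\ge1,\qquad\text{so that}\quad\mu_t(v^*)\le2\mu_t(v_1)\mu_t(v_2).
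\]

Let $f\ge0$, and let $g$ solve \eqref{eq:lin}. Define
\[
F_N=\sup_{0\le t\le T}\mu_t|P_Nf^\#|,\qquad\ff_N=\|\jb v^\beta F_N\|_{L^2_{x,v}},
\]
and define $G_N$ and $\fg_N$ from $g$ in the same way. Set
\begin{align*}
\|f\|_Z&=\Big(\sum_N(N^\alpha\zeta_N\ff_N)^2\Big)^{1/2},\\
\|f\|_W&=\sup_NN^{\alpha-\frac14}\big\|\jb v^{\beta-\frac12}P_N(\partial_t+v\cdot\nabla_x)f\big\|_{L^2([0,T]\times\R^{2d})}.
\end{align*}
If $A<\frac12$, let $\gamma=0$. Otherwise fix $\gamma$ with $A-\frac12<\gamma<\frac1{2\sigma}$. In both cases
\[
\epsilon_T=\sup_v\,\jb v^\gamma\Big(\int_0^Te^{-2\lambda t\jb v^{1/\sigma}}dt\Big)^{1/2}\longrightarrow0\qquad\text{as }T\to0 .
\]
This use of a weight that decreases in time is taken from \cite{CDP1}. We assume $\epsilon_T\le1$, and we shall prove
\begin{align}
\|g\|_Z&\le\|Sf_0\|_Z+C\epsilon_T^{1/2}\big(\|f\|_Z+\|f\|_W\big)\big(\|f\|_Z+\|g\|_Z\big),\label{eq:Z}\\
\|g\|_W&\le C\|f\|_Z\big(\|f\|_Z+\|g\|_Z\big).\label{eq:W}
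\end{align}

We keep the whole of $\nu_f$ on the left of the equation for $P_Ng$:
\[
(\partial_t+v\cdot\nabla_x+\nu_f)P_Ng=P_NQ^+(f,f)+R_N,\qquad R_N=\nu_fP_Ng-P_N(\nu_fg).
\]
Because $\nu_f\ge0$,
\begin{equation}\label{eq:duh}
G_N\le\mu_0|P_Nf_0|+\sup_{t\le T}\int_0^te^{-\lambda(t-t')\jb v^{1/\sigma}}\mu_{t'}\big|P_NQ^+(f,f)+R_N\big|^\#dt'.
\end{equation}

Fix $\varphi$ with $\int\varphi=1$, $\hat\varphi$ supported in the unit ball, $\varphi\simeq\jb x^{-d-1}$, and $|\partial^j\varphi|\lesssim_j\varphi$ for all $j$. (Convolve $\jb x^{-d-1}$ with a nonnegative band-limited Schwartz function.) Let $\varphi_N=N^d\varphi(N\cdot)$ and $\tilde F_N=C\varphi_N*_xF_N$. If $C$ is large, then
\[
F_N\le\tilde F_N,\qquad\mu_t|\nabla_xP_Nf^\#|+|\nabla_x\tilde F_N|\lesssim N\tilde F_N .
\]
Define $\tilde G_N$ in the same way. Since $\tilde F_N^2\lesssim\varphi_N*F_N^2$, the $L^2$ norm of $\tilde F_N(\cdot,v)$ on any line is $\lesssim N^\alpha\|F_N(\cdot,v)\|_{L^2}$. With $\underline N=\min(K,L)$, it follows that
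\begin{equation}\label{eq:line}
\|\tilde F_K(x-tv_1,v_1)\,\tilde G_L(x-tv_2,v_2)\|_{L^2_{t,x}}\lesssim\frac{\underline N^\alpha\,\|F_K(\cdot,v_1)\|_{L^2}\|G_L(\cdot,v_2)\|_{L^2}}{|v_1-v_2|^{1/2}} .
\end{equation}
The same bound holds if either factor is translated in $x$.

\subsection*{Gain Term}
We have $\mu_t|Q^+(P_Kf,P_Lf)^\#|\le2q_{KL}$, where $q_{KL}=Q^+(S\tilde F_K,S\tilde F_L)^\#$. Let $\gamma_0=\max(0,A-\frac12)\le\gamma$. Then
\begin{equation}\label{eq:q}
\begin{aligned}
\|\jb v^{\beta-\gamma_0}q_{KL}\|_{L^2_{t,x,v}}&\lesssim\underline N^\alpha\,\ff_K\ff_L,\\
\Big\|\jb v^\beta\int q_{KL}\,dt\Big\|_{L^2_{x,v}}&\lesssim\underline N^{\alpha-\frac12}\ff_K\ff_L .
\end{aligned}
\end{equation}
The first bound follows from \eqref{eq:line} and Lemma \ref{lem:vel} with $\beta_1=\beta-\gamma_0$, because
\[
(1+|u|)^A|u|^{-1/2}\lesssim(1+|u|^{-1/2})\jb{v_1}^{\gamma_0}\jb{v_2}^{\gamma_0}.
\]
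The second bound is \eqref{eq:K1} with $\kappa=0$.

In \eqref{eq:duh}, use Cauchy--Schwarz in $t'$ with the first bound, and take the geometric mean with the second. The contribution of the gain term to $\fg_N$ is then
\[
\lesssim\epsilon_T^{1/2}\sum_{\max(K,L)\gtrsim N}\underline N^{\alpha-\frac14}\ff_K\ff_L\lesssim\epsilon_T^{1/2}\|f\|_Z\sum_{L\gtrsim N}\ff_L .
\]
Since $\alpha>0$, Young's inequality for sequences shows that this is acceptable in \eqref{eq:Z}.

\subsection*{Loss Term}
Write $\nu_K=\nu_{P_Kf}$ and fix $v$. Integrate \eqref{eq:line} in $v_1=w$. Since
\[
\int\jb{v-w}^{2A}|v-w|^{-1}\jb w^{-2\beta}dw\lesssim\jb v^{2A-1},
\]
Cauchy--Schwarz gives
\begin{equation}\label{eq:l1}
\|\mu_t\,\nu_KP_Lg\|_{L^2_{t,x}}\lesssim\jb v^{A-\frac12}\,\underline N^\alpha\,\ff_K\,\|G_L(\cdot,v)\|_{L^2}.
\end{equation}
Summing \eqref{eq:q} and \eqref{eq:l1} over $\max(K,L)\gtrsim N$ proves \eqref{eq:W}, because $\sum_{L\gtrsim N}L^{-\alpha}\log(2L)\lesssim N^{\frac14-\alpha}$.

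For \eqref{eq:Z} we must improve \eqref{eq:l1} when $L\ll K$. We do so by applying the velocity averaging argument of \cite{GLPS} to the product, at the frequency scale of the smoother factor.

\begin{lemma}\label{lem:avg}
Let $\ff_K'=\ff_K+K^{-\alpha-\frac18}\|f\|_W$. There is $\epsilon>0$ such that, for $16L\le K$,
\[
\|\mu_t\,\nu_KP_Lg\|_{L^2_{t,x}}\lesssim\jb v^\gamma(L/K)^\epsilon L^\alpha\,\ff'_K\,\|G_L(\cdot,v)\|_{L^2}.
\]
\end{lemma}

\begin{proof}
Normalize so that $L^\alpha\|G_L(\cdot,v)\|_{L^2}=1$. It suffices to estimate $\nu_K\tilde G_L(x-tv,v)$. Let $\varrho=(L/K)^{1/2}$. By \eqref{eq:line}, the part of $\nu_K$ with $|v-w|\le\varrho$ contributes $\lesssim\varrho^{1/2}\ff_K$.

For the rest, extend $f^\#$ to be constant in time before $0$ and after $T$. Let $\chi\in C_c^\infty(\R)$ equal $1$ on $[0,1]$, and put
\[
\Theta(t,x,w)=\chi(t)\,\bar\bb(v-w)\,\mathbf 1_{|v-w|>\varrho}\,P_Kf(t,x,w)\,\tilde G_L(x-tv,v).
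\]
The spatial frequencies of $\Theta$ satisfy $|\xi|\ge K/4$. As $2\beta-3>d-1$,
\[
\int\frac{\jb w^{3-2\beta}\,dw}{1+L^{-2}(\tau+\xi\cdot w)^2}\lesssim\frac L{|\xi|}\qquad\text{for all }\tau\in\R .
\]
Write $\mathcal D=\partial_t+w\cdot\nabla_x$. Plancherel's theorem and Cauchy--Schwarz in $w$ yield
\[
\Big\|\int\Theta\,dw\Big\|_{L^2_{t,x}}\lesssim\Big(\frac LK\Big)^{1/2}\Big\|\jb w^{\beta-\frac32}\big(|\Theta|+L^{-1}|\mathcal D\Theta|\big)\Big\|_{L^2_{t,x,w}} .
\]

When $\mathcal D$ falls on $\tilde G_L$, it costs a factor $L|v-w|$. We bound that term, the term with $\chi'$, and $\Theta$ itself by \eqref{eq:line}. When $\mathcal D$ falls on $P_Kf$, we use $\|\tilde G_L(\cdot,v)\|_{L^\infty}\lesssim L^{1/2}$ and the norm $W$. The right side above is therefore
\[
\lesssim\jb v^{3/2}\Big(\frac LK\Big)^{1/2}\Big(\varrho^{-1/2}\ff_K+L^{-1/2}K^{\frac14-\alpha}\|f\|_W\Big)\lesssim\jb v^{3/2}\Big(\frac LK\Big)^{1/8}\ff_K' .
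\]
Since $\gamma>A-\frac12$, a weighted geometric mean of this bound and \eqref{eq:l1} proves the lemma.
\end{proof}

Now expand
\[
R_N=\sum_K\big(\nu_KP_Ng-P_N(\nu_Kg)\big).
\]
If $K\le N/16$, the summand is a commutator that involves only the pieces $P_Lg$ with $L\sim N$. By the mean value theorem and the translated form of \eqref{eq:line}, it gains a factor $K/N$ over \eqref{eq:l1}. If $K>N/16$, we estimate the two parts of the summand separately. Here $P_N(\nu_KP_Lg)$ vanishes unless $L\sim K$, or $K\sim N$ and $16L\le K$. In the latter case we use Lemma \ref{lem:avg}. Altogether,
\begin{align*}
\|\jb v^{\beta-\gamma}\mu_tR_N\|_{L^2_{t,x,v}}\lesssim{}&\sum_{K\le N/16}\frac KNK^\alpha\ff_K\sum_{L\sim N}\fg_L+N^\alpha\fg_N\sum_{K\gtrsim N}\ff_K\\
&+\sum_{L\sim K\gtrsim N}K^\alpha\ff_K\fg_L+\sum_{K\sim N}\ff_K'\sum_{L\le K}\Big(\frac LK\Big)^\epsilon L^\alpha\fg_L\\
\lesssim{}&\|f\|_Z\sum_{L\gtrsim N}\fg_L+\|g\|_Z\sum_{K\sim N}\ff'_K .
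\end{align*}
By Cauchy--Schwarz in time, $R_N$ contributes at most $\epsilon_T$ times this quantity to $\fg_N$. Multiply by $N^\alpha\zeta_N$ and take the $\ell^2$ norm, using $\zeta_N\le N^{1/16}$ for the part of $\ff_K'$ that involves $W$. This proves \eqref{eq:Z}.

\subsection*{Conclusion}
Suppose first that $f_0$ is band-limited in $x$ and compactly supported in $v$. Each iterate is then compactly supported in $v$. By induction, using Lemma \ref{lem:vel} at fixed time, each iterate and its transport derivative lie in $L^\infty_tL^2_vH^m_x$ for all $m$. So all the norms above are finite.

Let $D=\|Sf_0\|_Z$. If $T$ is small in terms of an upper bound for $D$, then \eqref{eq:Z} and \eqref{eq:W} give inductively
\[
\|f^{(j)}\|_Z\le2D,\qquad\|f^{(j)}\|_W\le8CD^2.
\]
Since $[f^{(j)}-f]_{[0,T]}\to0$ in $L^2$, Fatou's lemma gives $\|f\|_Z\le2D$. For general $f_0\ge0$, use the approximations $\mathbf 1_{|v|\le j}\,\varphi_j*f_0\ge0$. These do not increase $D$, and Theorem \ref{thm:crit}(3) gives the same bound in the limit.

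Taking $\psi=1$ and $\zeta_N=1$ yields the stated estimate. It also yields continuity in time, by dominated convergence in the sum that defines $\|f\|_Z$.

Finally, let $f_{0,j}\to f_0$ in $X^\alpha$. A convergent sequence has uniformly small tails in velocity and in frequency. We can therefore choose $\psi\to\infty$ and $\zeta_N\to\infty$ so slowly that $\|Sf_{0,j}\|_Z\le CR$ for all $j$, with $C$ independent of the sequence. The solutions then have uniformly small tails on $[0,T]$. For bounded velocities and frequencies they converge by Theorem \ref{thm:crit}(3). This proves continuous dependence.\qed

\section{Proof of Theorem \ref{thm:infl}}\label{sec:infl}

As in \cite{CH,CGSZ}, the datum consists of thin tubes that meet at the origin, together with a packet of almost stationary particles. In those papers the tubes destroy the packet. Here they are modulated, so that they imprint a fast oscillation on it. We choose the parameters $\varepsilon_1,\Xi,\eta_1,N,\delta_1$ in this order.

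\subsection*{The data}
Write $x=(x',x_d)$. Let $0\le G\in C_c^\infty(\R^{d-1})$ equal $1+\cos(\Xi y_1)$ on the ball of radius $2$. The function $\bar\bb$ is radial and nontrivial, so the support of $\bar\bb\,dw$ contains a point $w_0=(0,r_0)$ with $r_0>0$. For $\eta_1<r_0/2$, choose $0\le\chi_0\in C_c^\infty(B(w_0,\eta_1))$ with $t_0\int\bar\bb\chi_0=1$. Let $0\le\chi_1\in C_c^\infty(\R)$ equal $1$ on $|x_d|\le1+2r_0t_0$.

Fix nonnegative $U,V\in C_c^\infty(B(0,1))$ of unit $L^2$ norm, and let $V_{\delta_1}=\delta_1^{-d/2}V(\cdot/\delta_1)$. Put $f_0=g_0+h_0$, where
\begin{align*}
g_0(x,w)&=\chi_0(w)\,G\big(N(x'-x_dw'/w_d)\big)\,\chi_1(x_d),\\
h_0(x,v)&=\varepsilon_1N^{\frac d2-\alpha}\,U(Nx)\,V_{\delta_1}(v).
\end{align*}
Let $\epsilon_0=\frac{d-1}2-\alpha>0$. With constants independent of $N$,
\[
\|g_0\|_{X^\alpha}\lesssim N^{-\epsilon_0},\qquad\|g_0\|_{X^0}\lesssim N^{-\alpha-\epsilon_0},\qquad\|g_0\|_E\lesssim N^{-\frac{d-1}a}.
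\]
So for large $N$ we have $\|f_0\|_{X^\alpha}\le C\varepsilon_1$ and $\|f_0\|_{X^0}\le C\varepsilon_1N^{-\alpha}$, with $C$ independent of all five parameters. We take $C\varepsilon_1<\min(\varepsilon,\eta)$.

Let $f$ and $g$ be the global solutions with data $f_0$ and $g_0$. Then
\begin{equation}\label{eq:rep}
f^\#(t_0)=e^{-\Phi}f_0+\mathcal R,\qquad\Phi=\int_0^{t_0}\nu_f^\#\,dt,\qquad\|\mathcal R\|_{L^2}\le C\varepsilon_1^2N^{-\alpha}.
\end{equation}
The last bound follows from $0\le\mathcal R\le\cB_\infty(M,M)$, \eqref{eq:K1} and \eqref{eq:Mb}.

\subsection*{The damping factor}
Let $\Phi_0=\int_0^{t_0}\nu^\#_{Sg_0}dt$. For $|y|\le1$,
\[
\Phi_0(y/N,0)=t_0\int\bar\bb(w)\chi_0(w)\,G(y'-y_dw'/w_d)\,dw .
\]
As $\eta_1\to0$ this tends to $G(y')$, uniformly in $y$ and $N$. For fixed $N$, we also have $\Phi_0(x,v)\to\Phi_0(x,0)$ uniformly in $x$ as $v\to0$, by continuity of translations in $L^1_{\rm loc}$.

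To compare $\Phi$ with $\Phi_0$, let $I=[0,t_0]$ and $H=[f-Sg_0]_I$. Let $M_g$ be the majorant of $g$. By \eqref{eq:K3} and \eqref{eq:Mb}, $\|\cT_{M_g,I}\|\lesssim N^{-\epsilon_0}$. Moreover,
\[
[g-Sg_0]_I\le\cT_{M_g,I}\big(g_0+[g-Sg_0]_I\big),
\]
and the left side lies in $E$ by \eqref{eq:int}. Hence $\|[g-Sg_0]_I\|_E\lesssim N^{-\epsilon_0}\|g_0\|_E$ for large $N$. Iterating \eqref{eq:stab} gives $\|[f-g]_I\|_E\lesssim\|h_0\|_E$, which tends to $0$ with $\delta_1$ because $a<2$. So, for $\delta_1$ small in terms of $N$,
\[
\|H\|_E\lesssim N^{-\frac{d-1}a-\epsilon_0}.
\]

Let $\mathsf B=B(0,1/N)$ and $k_u(x)=\int_0^{t_0}\mathbf 1_{\mathsf B}(x-tu)\,dt$. For $0<\varsigma<1$ we have $\|k_u\|_{L^1}\lesssim N^{-d}$ and $\|k_u\|_{L^\infty}\lesssim(N|u|)^{-\varsigma}$. Thus, for $|v|\le1$ and $u=v-w$,
\begin{align*}
N^d\int_{\mathsf B}|\Phi-\Phi_0|(x,v)\,dx&\lesssim N^d\int\jb u\,\|k_u\|_{L^{a'}}\|H(\cdot,w)\|_{L^a}\,dw\\
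&\lesssim N^{\frac{d-\varsigma}a}\,\big\|\jb u|u|^{-\varsigma/a}\jb w^{-k}\big\|_{L^{a'}_w}\|H\|_E .
\end{align*}
Here $a'=d+1$ and $a'/a=d$. Since $k>1$, the $L^{a'}_w$ norm is finite when $\varsigma$ is close to $1$. The right side is then $O(N^{\frac{1-\varsigma}a-\epsilon_0})$, which tends to $0$ when $\varsigma$ is close enough to $1$.

For fixed $\Xi$, successive choices of $\eta_1$, $N$ and $\delta_1$ therefore make
\begin{equation}\label{eq:close}
\sup_{|v|\le\delta_1}\int_{|y|\le1}|\Phi(y/N,v)-G(y')|\,dy
\end{equation}
as small as we wish.

\subsection*{Testing the solution}
Let $\Psi=N^{d/2}U(Nx)\cos(\Xi Nx_1)V_{\delta_1}(v)$. Then $\|\Psi\|_{L^2}\le1$. Since $\alpha<\frac d2$, we also have $\|\Psi\|_{L^2_vH^{-\alpha}_x}\le C(N\Xi)^{-\alpha}$. As $\Xi\to\infty$,
\[
\int U(y)^2e^{-G(y')}\cos(\Xi y_1)\,dy\longrightarrow\frac1{2\pi}\int_0^{2\pi}e^{-1-\cos\theta}\cos\theta\,d\theta=:-c_0<0 .
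\]
For small $\delta_1$, the function $g_0$ vanishes on the support of $\Psi$. Take $\varepsilon_1$ so small that $C\varepsilon_1\le c_0/4$ in \eqref{eq:rep}. Take $\Xi$ large, and then make \eqref{eq:close} small. Since $|e^{-\Phi}-e^{-G}|\le|\Phi-G|$, \eqref{eq:rep} gives
\[
\Big|\iint f^\#(t_0)\Psi\,dx\,dv\Big|\ge\frac{c_0}2\,\varepsilon_1N^{-\alpha}.
\]
Free transport preserves the norm of $L^2(|v|\le1;H^\alpha_x)$, so
\[
\|f(t_0)\|_{L^2(|v|\le1;H^\alpha_x)}\ge C^{-1}\varepsilon_1\Xi^\alpha .
\]
Because $\alpha>0$, this exceeds $\varepsilon^{-1}$ when $\Xi$ is large.\qed

\end{document}
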